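\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\pd}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Dom}{\operatorname{Dom}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\av}[1]{\langle #1\rangle}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
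\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title[Composite waves of large amplitude]{Stability of Large-Amplitude Composite Waves of Planar Viscous Shock and Rarefaction for Barotropic Navier-Stokes Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

We show that the superposition of a planar rarefaction wave and a planar viscous shock need not be weak to be time-asymptotically stable for the barotropic Navier-Stokes equations on $\R\times\T^2$. The perturbations are small in $H^2$, with no zero-mass or decay condition. The rarefaction may have any strength. The shock may have any strength, provided its linearization has no non-decaying transverse eigenmode. We verify this condition under an explicit inequality which, for any given viscosities, admits shocks of every Mach number. In one space dimension no condition on either wave is needed. The main step is an energy estimate for two flux variables that vanish on all translates of the shock profile.

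\section{Introduction}

Consider the compressible barotropic Navier-Stokes equations
\begin{equation}\label{NS}
\begin{cases}
\pd_t\rho+\dv(\rho u)=0,\\
\pd_t(\rho u)+\dv(\rho u\otimes u)+\nabla p=\LL u:=\mu\Delta u+(\mu+\lambda)\nabla\dv u,
\end{cases}
\end{equation}
for the density $\rho>0$ and the velocity $u\in\R^3$ at $x=(x_1,x')\in\Omega:=\R\times\T^2$, where $\T=\R/\mathbb Z$. The pressure is $p=\rho^\gamma$ with $\gamma\ge1$. The viscosities are constants with $\mu>0$ and $2\mu+3\lambda\ge0$. Put
\[
v=1/\rho,\quad p(v)=v^{-\gamma},\quad \kappa(v)=-p'(v),\quad \nu=2\mu+\lambda,\quad D_t=\pd_t+u\cdot\nabla .
\]
Then $\LL=\nu\nabla\dv-\mu\curl\curl$, and \eqref{NS} becomes
\begin{equation}\label{NSv}
D_tv=v\dv u,\qquad D_tu=v\kappa(v)\nabla v+v\LL u .
\end{equation}
We prescribe data $(v_0,u_0)$ that tend to $(v_\pm,u_{1\pm}e_1)$ as $x_1\to\pm\infty$, where $e_1=(1,0,0)^t$.

For large times the solution should resemble the Riemann solution of the Euler equations with these end states, each shock being replaced by its viscous profile. We treat the case of a 1-rarefaction followed by a 2-shock, and ask how strong the two waves may be.

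In one dimension each wave alone is stable at any amplitude. For rarefactions this is due to Matsumura-Nishihara \cite{MN86,MN92}. For shocks, the antiderivative method of Matsumura-Nishihara \cite{MN85} and Goodman \cite{G86} was extended to arbitrary strength by He-Huang \cite{HH}. Like Vasseur-Yao \cite{VY}, they use the effective velocity (see \cite{BD}). Mascia-Zumbrun \cite{MZ} derived the nonlinear stability of strong shocks from spectral stability. These results on shocks need perturbations that are better localized than $L^2$, and this is not compatible with the error created by a rarefaction. Kang-Vasseur-Wang \cite{KVW} proved the stability of the composite of two weak waves by the $L^2$ method of $a$-contraction with shifts \cite{KV}. More recently, Zhang-Zhao \cite{ZZ} allowed large perturbations of a single weak shock. For the Navier-Stokes-Fourier system, Chen \cite{Ch} studied decay rates toward composite waves, and Huang-Kang-Lee-Oh \cite{HKLO} combined a strong rarefaction with a weak shock in an inflow problem.

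In three dimensions, planar rarefactions were treated by Li-Wang-Wang \cite{LWW} and Duan-Huang-Li-Xu \cite{DHLX}. Weak planar shocks were treated by Wang-Wang \cite{WW} and Kang-Lee \cite{KL} on $\Omega$, and by Huang-Xu \cite{HX} for the Navier-Stokes-Fourier system on $\R^3$. For strong planar shocks there is the numerical spectral study of Humpherys-Lyng-Zumbrun \cite{HLZ}. The work closest to ours is that of Shi-Wang \cite{SW}. They proved that the rarefaction-shock composite wave of \eqref{NS} is stable under small $H^2$ perturbations when both waves are sufficiently weak. As far as we know, every result on this composite wave for the Navier-Stokes equations assumes a weak shock, even in one dimension. The $a$-contraction property itself can fail for strong viscous shocks, as Blochas-Cheng \cite{BC} showed for some models.

Theorem \ref{main} below removes the smallness of the rarefaction from the theorem of \cite{SW}. It replaces the smallness of the shock by a linear condition on the transverse modes of the shock alone, which we verify under the explicit inequality \eqref{explicit}. In one dimension the condition is void, so the stability result of \cite{KVW} extends to all amplitudes.

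The proof does not use $a$-contraction. Let $s$ be the mass flux through the shock, and work in the frame of the shock. For a planar flow, the quantities
\[
F_1=u_1+sv,\qquad F_2=s(u_1-\nu\pd_1v)-p(v)+\text{const}
\]
vanish on every translate of the profile and satisfy exactly
\[
\rho D_tF_1=\pd_1F_2+\nu\pd_1^2F_1,\qquad \rho D_tF_2=\kappa(v)\pd_1F_1 .
\]
Compression therefore dissipates $F_1^2+F_2^2/\kappa(v)$, whatever the amplitude. This is the quadratic form that \cite{MN85,VY,HH} apply to antiderivatives, and flux variables are known as a substitute for antiderivatives from Goodman \cite{G91} and from Evans function computations \cite{BHLZ}. Our point is that $F$ is a local function of the solution, so that the estimate can be closed nonlinearly without any localization and in the presence of a strong rarefaction. This requires a weight adapted to both waves and a cubic correction of the energy.

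Section \ref{s2} describes the waves and states the theorem. Section \ref{s3} contains the linear tools and reduces the theorem to a priori estimates, which are proved in Section \ref{s4}.

\section{Preliminaries and main result}\label{s2}

We fix $0<\underline v<v_m<v_+$ and $u_{1+}\in\R$, and let $v_-\in[\underline v,v_m]$. The letters $C$ and $c_0$ denote positive constants that depend only on $\gamma,\mu,\lambda,\underline v$ and the shock profile. We set
\[
s=\Big(\frac{p(v_m)-p(v_+)}{v_+-v_m}\Big)^{1/2},\qquad \sigma=u_{1+}+sv_+,\qquad u_{1m}=\sigma-sv_m .
\]
Then $(v_m,u_{1m})$ is joined to $(v_+,u_{1+})$ by a Lax 2-shock of speed $\sigma$, and every 2-shock arises in this way.

\subsection{Planar rarefaction wave}
Let $c(v)=\sqrt{\kappa(v)}$. The first characteristic speed of the Euler equations is $\lambda_1=u_1-vc(v)$. The 1-rarefaction curve through the middle state is
\begin{equation}\label{curve}
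u_1=u_{1m}-\int_v^{v_m}c(y)\,dy,\qquad 0<v\le v_m .
\end{equation}
Along it $d\lambda_1/dv=-vc'(v)>0$, so $\lambda_1$ is a smooth parameter on the curve. Let $(v_-,u_{1-})$ lie on \eqref{curve}, and let $w_-\le w_m$ be the values of $\lambda_1$ at $v_-$ and $v_m$. The rarefaction wave $(v^r,u_1^r)(x_1/t)$ is the point of \eqref{curve} where $\lambda_1=\max\{w_-,\min\{x_1/t,w_m\}\}$. Its strength is $\delta_R=v_m-v_-$.

\subsection{Approximate rarefaction wave}
As in \cite{MN86}, let $w$ solve
\[
\pd_tw+w\pd_1w=0,\qquad w(0,x_1)=w_0(x_1):=\frac{w_m+w_-}2+\frac{w_m-w_-}2\tanh x_1 .
\]
Given $t_0\ge1$, let $(v^R,u_1^R)(t,x_1)$ be the point of \eqref{curve} where $\lambda_1=w(t_0+t,x_1)$. It is a smooth solution of the Euler equations. Put
\[
r=\pd_1v^R,\qquad \omega(t)=\min\{\delta_R,(t_0+t)^{-1}\},\qquad \eta=\omega(0)=\min\{\delta_R,t_0^{-1}\}.
\]

\begin{lemma}\label{rare}
The following hold for $t\ge0$.
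\begin{enumerate}
\item $0\le r\le C\omega$, \ $\pd_1u_1^R=c(v^R)r$, \ and $\pd_tv^R=-(u_1^R-v^Rc(v^R))r$.
\item For $2\le j\le4$, \ $|\pd_1^j(v^R,u_1^R)|\le Cr$ and $\norm{\pd_1^j(v^R,u_1^R)}_{L^1(\R)}\le C\omega$.
\item $0\le v_m-v^R+r\le C\delta_R\min\{1,e^{-2(x_1-w_m(t_0+t))}\}$.
\item $\sup_{x_1}|(v^R,u_1^R)(t,x_1)-(v^r,u_1^r)(x_1/t)|\to0$ as $t\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\tau=t_0+t$, $x_1=y+\tau w_0(y)$ and $J=1+\tau w_0'(y)$. Then $w=w_0(y)$, $\pd_1w=w_0'/J$ and $\pd_1^2w=w_0''/J^3$. Since $|w_0^{(j)}|\le Cw_0'$, we get $|\pd_1^jw|\le Cw_0'/J^3$ for $2\le j\le4$. Moreover $dx_1=J\,dy$, and $w_0'$ is comparable to $h=\delta_Re^{-2|y|}$. Hence
\[
\norm{\pd_1^jw}_{L^1}\le C\int_0^{\delta_R}\frac{dh}{(1+\tau h)^2}\le C\omega,\qquad
\norm{(\pd_1w)^2}_{L^1}\le C\norm{\pd_1w}_{L^\infty}\le C\omega .
\]
The chain rule gives (1) and (2), and (3) follows from $y\ge x_1-\tau w_m$. Statement (4) is in \cite{MN86}. The delay $t_0$ does not affect it, because the fan is a Lipschitz function of $x_1/t$ that is constant near $\pm\infty$.
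\end{proof}

\subsection{Planar viscous shock}
The travelling wave $(v^s,u_1^s)(\xi)$ of speed $\sigma$ from the middle state to the right state is given by
\begin{equation}\label{profile}
u_1^s=\sigma-sv^s,\qquad s\nu(v^s)'=H(v^s),\qquad H(v):=p(v_m)-p(v)-s^2(v-v_m).
\end{equation}
The function $H$ is strictly concave and vanishes at $v_m$ and $v_+$. Thus $c(v_+)<s<c(v_m)$, and \eqref{profile} has an increasing solution from $v_m$ to $v_+$, unique up to translation. We fix one such solution and write $q_0=(v^s)'$. Both zeros of $H$ are simple, so there are $\alpha_\pm>0$ such that
\begin{equation}\label{q}
\begin{gathered}
s\nu q_0'=(\kappa(v^s)-s^2)q_0,\qquad |q_0^{(j)}|\le Cq_0\quad(j\le3),\\
c_0e^{-\alpha_\pm|\xi|}\le q_0(\xi)\le Ce^{-\alpha_\pm|\xi|}\quad\text{for }\pm\xi\ge0 .
\end{gathered}
\end{equation}

In the frame of the shock, the linearization of \eqref{NSv} at the profile is $\pd_tZ=\cL Z$. Here $Z=(\varphi,\zeta)$ and
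\begin{equation}\label{L}
\cL Z=\begin{pmatrix}
v^s(s\pd_1\varphi+\dv\zeta)-q_0(\zeta_1+s\varphi)\\[2pt]
v^s\big(s\pd_1\zeta+\nabla(\kappa(v^s)\varphi)+\LL\zeta\big)+sq_0(\zeta_1+s\varphi)e_1
\end{pmatrix}.
\end{equation}
We let $\cL$ act on the non-zero transverse modes:
\[
\cH=\Big\{Z\in L^2(\Omega;\mathbb C^4):\int_{\T^2}Z\,dx'=0\Big\},\qquad
\Dom\cL=\{Z\in\cH:\zeta\in H^1,\ \cL Z\in L^2\}.
\]

\begin{definition}
The shock is \emph{transversally stable} if $\cL$ has no eigenvalue $z$ with $\re z\ge0$ in $\cH$.
\end{definition}

Our sufficient condition for this property involves the number
\begin{equation}\label{Gamma}
\Gamma(v_m,v_+)=\max_{v_m\le v\le v_+}\Theta(v),\qquad
\Theta(v)=\frac{H(v)}{s^2v}\Big[(\gamma+1)^2\frac{H(v)}v+\kappa(v)\Big(\gamma+2-\frac{s^2}{\kappa(v)}\Big)^2\Big].
\end{equation}

\subsection{Notations}
We write $\norm\cdot$ for the $L^2$ norm, $\av h=\int_{\T^2}h\,dx'$ and $h^{\ne}=h-\av h$. Given a shift $X(t)$, set
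\begin{gather*}
(v^S,u_1^S)=(v^s,u_1^s)\big(x_1-\sigma(t_0+t)-X(t)\big),\\
\bar v=v^R+v^S-v_m,\qquad \bar u_1=u_1^R+u_1^S-u_{1m},\qquad \bar u=\bar u_1e_1,\\
q=\pd_1v^S,\qquad b=q+r=\pd_1\bar v,\qquad U=(\phi,\psi)=(v-\bar v,u-\bar u).
\end{gather*}
The composite wave with $X\equiv0$ is denoted by $(\tilde v,\tilde u)$.

\subsection{Main result}

\begin{theorem}\label{main}
Let $\gamma\ge1$, $u_{1+}\in\R$ and $0<\underline v<v_m<v_+$ be arbitrary. Assume one of the following.
\begin{enumerate}
\item[(a)] The shock satisfies
\begin{equation}\label{explicit}
\Gamma(v_m,v_+)<16\pi^2\mu(2\mu+\lambda).
\end{equation}
\item[(b)] More generally, the shock is transversally stable.
\item[(c)] The shock is arbitrary, and the initial data below are independent of $x'$.
\end{enumerate}
Then there are $\eps_0,C>0$ with the following property. Let $v_-\in[\underline v,v_m]$, choose $t_0\ge1$ so that $\eta=\min\{\delta_R,t_0^{-1}\}\le\eps_0$, and suppose that
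\[
\eps:=\norm{(v_0,u_0)-(\tilde v,\tilde u)(0)}_{H^2(\Omega)}\le\eps_0 .
\]
Then \eqref{NSv} has a unique global strong solution. There is a shift $X\in C^1([0,\infty))$ with $|X(0)|\le C\eps$ such that $U\in C([0,\infty);H^2)$ and
\begin{equation}\label{global}
\sup_{t\ge0}\norm U_{H^2}^2+\int_0^\infty\Big(|\dot X|^2+\norm{\sqrt b\,U}^2+\norm{\nabla\phi}_{H^1}^2+\norm{\nabla\psi}_{H^2}^2\Big)dt\le C(\eps^2+\eta^{1/3}).
\end{equation}
As $t\to\infty$, we have $\dot X(t)\to0$ and
\begin{equation}\label{limit}
\sup_{x\in\Omega}\Big|(v,u)(t,x)-\Big(v^r\big(\tfrac{x_1}t\big)+v^S-v_m,\ \big(u_1^r\big(\tfrac{x_1}t\big)+u_1^S-u_{1m}\big)e_1\Big)\Big|\to0 .
\end{equation}
\end{theorem}

\begin{remark}
The condition $\eta\le\eps_0$ does not restrict the end states. For a weak rarefaction one may take $t_0=1$, which is the ansatz of \cite{SW}. For a strong rarefaction one takes $t_0\ge1/\eps_0$, so that the fan has already opened at $t=0$. A slowly varying ansatz is customary for strong rarefactions; see \cite{MN92,NYZ,HKLO}. Case (c) contains the one-dimensional system, with both amplitudes arbitrary.
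\end{remark}

\begin{remark}
For fixed $v_+$ we have $\Gamma=O((v_+-v_m)^2)$, so \eqref{explicit} holds for weak shocks. It also holds for many strong ones. Indeed $\Gamma(kv_m,kv_+)=k^{-\gamma-1}\Gamma(v_m,v_+)$, while the Mach number $s/c(v_+)$ depends only on $v_+/v_m$. For any given viscosities, \eqref{explicit} therefore admits every Mach number once the density is low enough. As a numerical example, take $\gamma=2$, $v_m=1$, $v_+=2$. Then $H\le1/5$ and $\Gamma<10$, so $\mu\nu\ge1/15$ suffices. If the transverse period is $L$, rescaling turns \eqref{explicit} into $L^2\Gamma<16\pi^2\mu\nu$. Thus every shock is covered in a sufficiently thin channel.
\end{remark}

\begin{remark}
By Lemma \ref{semigroup}, (b) is equivalent to the decay of the linearized flow on $\cH$. We do not prove that every shock satisfies (b). Also, our $\eps_0$ depends on the shock. We do not recover the uniformity of $\eps_0$ as $v_m\to v_+$ that $a$-contraction gives in \cite{KVW,SW}.
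\end{remark}

\section{Proof of the main result}\label{s3}

The Galilean transformation $x_1\mapsto x_1-\sigma(t_0+t)$, $u_1\mapsto u_1-\sigma$ preserves the equations and the construction above. From now on we therefore take $\sigma=0$, so that
\[
u_1^S=-sv^S,\qquad u_{1m}=-sv_m,\qquad w_m=-v_m(s+c(v_m))<0 .
\]

\subsection{Some inequalities}
We use the embeddings $H^1(\Omega)\subset L^k$ for $2\le k\le6$, the Poincar\'e inequality $4\pi^2\av{|h^{\ne}|^2}\le\av{|\nabla_{x'}h|^2}$, and the following inequality for $h\in H^2(\Omega)$ (see \cite{LWW22}):
\begin{equation}\label{GN}
\norm h_{L^\infty}\le C\norm h^{1/2}\norm{\pd_1h}^{1/2}+C\norm{\nabla h}^{1/2}\norm{\nabla^2h}^{1/2}.
\end{equation}
The next lemma inverts the linearized profile equation.

\begin{lemma}\label{hardy}
If $\Phi\in H^1(\R)$ and $\int\Phi q_0^2\,d\xi=0$, then
\[
\int q_0\Phi^2\,d\xi\le C\int q_0\big|s\nu\Phi'-(\kappa(v^s)-s^2)\Phi\big|^2d\xi .
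\]
\end{lemma}

\begin{proof}
Let $y=\Phi/q_0$. By \eqref{q}, the integral on the right equals $s^2\nu^2\int q_0^3|y'|^2$. Since $\int q_0^3y=0$, the left side is at most $\int q_0^3|y-y(0)|^2$. If $h(0)=0$ and $\alpha>0$, integration by parts gives $\alpha\int_0^Re^{-\alpha\xi}h^2\le2\int_0^Re^{-\alpha\xi}hh'$ for every $R>0$. Hence
\[
\int_0^\infty e^{-\alpha\xi}h^2\le4\alpha^{-2}\int_0^\infty e^{-\alpha\xi}|h'|^2 .
\]
Apply this to $h=y-y(0)$ on each half-line, with $\alpha=3\alpha_\pm$, and use \eqref{q}.
\end{proof}

\subsection{The linearized operator on transverse modes}
In this subsection $\kappa=\kappa(v^s)$ and $\ell=q_0/v^s$. We give $\cH$ the equivalent inner product
\[
(Z,Z^\sharp)_*=\int_\Omega\frac1{v^s}\Big(\varphi\overline{\varphi^\sharp}+\frac1\kappa\,\zeta\cdot\overline{\zeta^\sharp}\Big)dx .
\]

\begin{lemma}\label{criterion}
For $Z\in\Dom\cL$,
\begin{equation}\label{linear}
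-\re(\cL Z,Z)_*\ge\int_\Omega\frac1\kappa\Big(\mu|\nabla_{x'}\zeta|^2+\mu\Big|\pd_1\zeta+\frac{\gamma+1}2\ell\zeta\Big|^2-\frac{\Theta(v^s)}{4\nu}|\zeta|^2\Big)dx .
\end{equation}
In particular, \eqref{explicit} implies transversal stability.
\end{lemma}

\begin{proof}
The first row of \eqref{L} shows that $\pd_1\varphi\in L^2$. Each term of the second row lies in $H^{-1}$ and is paired with an $H^1$ function. We may therefore integrate by parts. Since $\pd_1(1/\kappa)=(\gamma+1)\ell/\kappa$, we obtain
\begin{align*}
-\re(\cL Z,Z)_*={}&\int\ell\Big[s|\varphi|^2+\Big(\gamma+2-\frac{s^2}\kappa\Big)\re(\varphi\overline{\zeta_1})+\frac s\kappa\Big(\frac{\gamma+1}2|\zeta|^2-|\zeta_1|^2\Big)\Big]\\
&+\int\frac\mu\kappa\Big[|\nabla\zeta|^2+(\gamma+1)\ell\re(\pd_1\zeta\cdot\overline\zeta)\Big]\\
&+\int\frac{\mu+\lambda}\kappa\Big[|\dv\zeta|^2+(\gamma+1)\ell\re(\overline{\zeta_1}\dv\zeta)\Big].
\end{align*}
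The last term of the first line is nonnegative because $\gamma\ge1$, and $\mu+\lambda>0$. Complete the squares in $\varphi$, $\pd_1\zeta$ and $\dv\zeta$. The loss is at most $|\zeta|^2/\kappa$ times
\[
\frac{\kappa\ell}{4s}\Big(\gamma+2-\frac{s^2}\kappa\Big)^2+\frac\nu4(\gamma+1)^2\ell^2=\frac{\Theta(v^s)}{4\nu},
\]
where we used $\ell=H(v^s)/(s\nu v^s)$. This proves \eqref{linear}.

Now assume \eqref{explicit}, and let $\cL Z=zZ$ with $\re z\ge0$. By \eqref{linear} and the Poincar\'e inequality, $(4\pi^2\mu-\Gamma/(4\nu))\int|\zeta|^2/\kappa\le0$, so $\zeta=0$. The last two components of $\cL Z=zZ$ then give $\nabla_{x'}\varphi=0$. As $\av\varphi=0$, we conclude that $\varphi=0$.
\end{proof}

We need two standard facts about a densely defined operator $\cL$ on a Hilbert space \cite[Theorems II.3.15 and V.1.11]{EN}. If $\cL-z_0$ is dissipative and $z-\cL$ is onto for some $z>z_0$, then $\cL$ generates a $C_0$-semigroup (Lumer-Phillips). If in addition the resolvent exists and is uniformly bounded on $\{\re z>0\}$, the semigroup decays exponentially (Gearhart-Pr\"uss).

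\begin{lemma}\label{semigroup}
The operator $\cL$ generates a $C_0$-semigroup on $\cH$. If the shock is transversally stable, then $\norm{e^{t\cL}}\le Ce^{-c_0t}$.
\end{lemma}

\begin{proof}
Since $\ell^2+\Theta(v^s)\le Cq_0$, \eqref{linear} and the Poincar\'e inequality give
\begin{equation}\label{garding}
c_0\norm\zeta_{H^1}^2\le-\re(\cL Z,Z)_*+C\int q_0|\zeta|^2 .
\end{equation}
So $\cL-z_0$ is dissipative for some $z_0>0$. To solve $(z-\cL)Z=g\in\cH$ for large real $z$, add $\delta v^s\Delta\varphi$, $\delta>0$, to the first row of $\cL$. By the computation leading to \eqref{garding}, the resulting sesquilinear form is coercive on $H^1\cap\cH$. The Lax-Milgram solutions are bounded in $L^2\times H^1$ uniformly in $\delta$. A weak limit as $\delta\to0$ solves the equation and lies in $\Dom\cL$. Thus $\cL$ is a generator.

Assume transversal stability. We claim that
\begin{equation}\label{resolvent}
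\norm Z\le C\norm{(z-\cL)Z}\qquad(\re z\ge0,\ Z\in\Dom\cL).
\end{equation}
If not, there are $z_n$ and $Z_n=(\varphi_n,\zeta_n)$ with $\re z_n\ge0$, $\norm{Z_n}=1$ and $(z_n-\cL)Z_n\to0$. By \eqref{garding},
\begin{equation}\label{compact}
\norm{\zeta_n}_{H^1}^2\le C\int q_0|\zeta_n|^2+o(1).
\end{equation}
Pass to a subsequence such that $Z_n\rightharpoonup Z$ in $L^2\times H^1$, and either $|z_n|\to\infty$ or $z_n\to z$. The map $\cL:L^2\times H^1\to H^{-1}$ is bounded, so $z_nZ_n$ is bounded in $H^{-1}$. In the first case this forces $Z=0$. In the second case $\cL Z=zZ$, and again $Z=0$. Since $q_0$ vanishes at infinity, Rellich's theorem and \eqref{compact} give $\zeta_n\to0$ in $H^1$. For the same reason $\ell\varphi_n\to0$ in $H^{-1}$. The second row of \eqref{L} now gives
\[
\nabla(\kappa\varphi_n)-z_n\zeta_n/v^s\to0\quad\text{in }H^{-1}.
\]
Test this with $B_n=\nabla\Delta^{-1}\varphi_n$. All frequencies of $\varphi_n$ have modulus at least $2\pi$. Hence $\norm{B_n}_{H^1}\le C$ and $|z_n|\norm{B_n}\le C\norm{z_n\varphi_n}_{H^{-1}}\le C$. We find $\int\kappa|\varphi_n|^2\le C\norm{\zeta_n}+o(1)\to0$, which contradicts $\norm{Z_n}=1$.

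The resolvent set contains all large real numbers, and the norm of the resolvent blows up at its boundary. By \eqref{resolvent}, it therefore contains $\{\re z\ge0\}$, with a uniform bound there. The Gearhart-Pr\"uss theorem finishes the proof.
\end{proof}

\subsection{Construction of the weight functions and the shift}
For constants $\beta,K>0$ we use the weights
\begin{equation}\label{weight}
a_{\beta,K}=\exp(\beta v^S-Kv^R).
\end{equation}
They are bounded above and below by positive constants. Weights that vary monotonically across a wave go back to \cite{G86}; see also \cite{MZ,KV}.

The shift is defined by the orthogonality condition
\begin{equation}\label{orth}
I(t,X):=\int_\Omega\big(v-v^R-v^s(x_1-X)+v_m\big)\,q_0(x_1-X)^2\,dx=\int_\Omega\phi q^2\,dx=0 .
\end{equation}
Whenever $\norm\phi_{L^\infty}$ is small enough,
\begin{equation}\label{IX}
\pd_XI=\int_\R q_0^3\,d\xi-2\int_\Omega\phi q\,\pd_1q\,dx\ge\frac12\int_\R q_0^3\,d\xi>0 .
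\end{equation}

\subsection{Proof of Theorem \ref{main}}
The local theory is classical; see \cite{Na,So} and compare \cite[Proposition 3.1]{SW}.

\begin{proposition}[Local existence]\label{local}
Let $(v_0,u_0)-(\tilde v,\tilde u)(0)\in H^2$ and $\inf v_0>0$. Then \eqref{NSv} has a unique solution on a maximal interval $[0,T^*)$ such that, for each $T<T^*$,
\[
(v-\tilde v,u-\tilde u)\in C([0,T];H^2),\qquad u-\tilde u\in L^2(0,T;H^3),\qquad \inf_{[0,T]\times\Omega}v>0 .
\]
If $T^*<\infty$, then $\norm{(v-\tilde v,u-\tilde u)}_{H^2}+\norm{1/v}_{L^\infty}$ is unbounded on $[0,T^*)$.
\end{proposition}

Define
\[
G_0=\int_\Omega b(\phi^2+\psi_1^2)\,dx,\qquad G=\int_\Omega b|U|^2dx,\qquad \cD=G+\norm{\nabla\phi}_{H^1}^2+\norm{\nabla\psi}_{H^2}^2 .
\]

\begin{proposition}[A priori estimates]\label{apriori}
Assume that the shock is transversally stable or that the solution is independent of $x'$. There are $\chi_0,C>0$, independent of $T$, $t_0$ and $v_-$, with the following property. Let $T<T^*$ and $\eta\le\chi_0$. Let $X\in C^1([0,T])$ satisfy \eqref{orth} and
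\begin{equation}\label{assume}
\chi:=\sup_{[0,T]}\norm U_{H^2}\le\chi_0,\qquad |X(t)|\le1+\tfrac12|w_m|t\quad\text{on }[0,T].
\end{equation}
Then, for $t\le T$,
\begin{gather}
\norm{U(t)}_{H^2}^2+\int_0^t(\cD+|\dot X|^2)\,d\tau\le C\big(\norm{U(0)}_{H^2}^2+\eta^{1/3}\big),\label{ap1}\\
|\dot X|\le C(G_0^{1/2}+\omega)\le C(\norm U_{L^\infty}+\omega).\label{ap2}
\end{gather}
\end{proposition}

We deduce the theorem from these propositions. By Lemma \ref{criterion}, (a) implies (b). In case (c), uniqueness shows that the solution stays independent of $x'$. So Proposition \ref{apriori} applies in all three cases.

The function $I$ is $C^1$ and $|I(0,0)|\le C\eps$. By \eqref{IX}, there is a root $X(0)$ of $I(0,\cdot)$ with $|X(0)|\le C\eps$, and then $\norm{U(0)}_{H^2}\le C\eps$. The implicit function theorem continues this root as a $C^1$ function. Let $T_1>0$ be the supremum of the times $T<T^*$ up to which it exists and \eqref{assume} holds. If $\eps_0$ is small, \eqref{ap1} and \eqref{ap2} give, on $[0,T_1)$,
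\[
\norm U_{H^2}\le\chi_0/2,\qquad |\dot X|\le|w_m|/4,\qquad |X(t)|\le\tfrac12+\tfrac14|w_m|t .
\]
Suppose $T_1<\infty$. Then $X$ has a limit at $T_1$, and $T_1<T^*$ by Proposition \ref{local}. By \eqref{IX} and continuity, $X$ and \eqref{assume} extend beyond $T_1$, a contradiction. So $T_1=\infty$, and \eqref{global} follows.

By \eqref{global} and the equations \eqref{pert} below, $\norm{\pd_tU}$ is bounded. Hence $\frac d{dt}\norm{\nabla U}^2=-2\int\Delta U\cdot\pd_tU$ is bounded. Since $\norm{\nabla U}^2$ is integrable in time, it tends to zero. Then $\norm U_{L^\infty}\to0$ by \eqref{GN}, and $\dot X\to0$ by \eqref{ap2}. Lemma \ref{rare}(4) gives \eqref{limit}. \qed

\section{Proof of Proposition \ref{apriori}}\label{s4}

We take $\chi_0$ so small that $\underline v/2\le v\le2v_+$. The error terms will be measured by
\begin{align*}
\cR(t)&=(\chi+\eta^{1/2})\cD+\omega^{4/3},\\
\cB(t)&=\norm{U(0)}_{H^2}^2+\eta^{1/3}+\chi\norm{U(t)}^2+(\chi+\eta^{1/2})\int_0^t\cD\,d\tau .
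\end{align*}
Since $\omega(t)\le\min\{\eta,1/t\}$, we have $\int_0^\infty\omega^{4/3}\le4\eta^{1/3}$. Thus $\int_0^t\cR\le4\cB(t)$.

\subsection{Wave interaction estimates}
The errors of the ansatz are dominated by
\[
\cE=\sum_{j=2}^4|\pd_1^j(v^R,u_1^R)|+(v^S-v_m+q)(v_m-v^R+r).
\]

\begin{lemma}\label{interaction}
We have $\norm\cE_{L^1}+\norm\cE_{L^\infty}\le C\omega$ and
\begin{equation}\label{EU}
\int_\Omega\cE\big(\cE+|U|+|\nabla U|+|\nabla^2U|\big)dx\le C\cR .
\end{equation}
\end{lemma}

\begin{proof}
The sum in $\cE$ is covered by Lemma \ref{rare}. Let $\alpha=\min\{\alpha_-,2\}$ and $x_R=w_m(t_0+t)$. By \eqref{q} and Lemma \ref{rare}(3), the product in $\cE$ is at most
\[
C\delta_R\min\{1,e^{\alpha(x_1-X)}\}\min\{1,e^{-\alpha(x_1-x_R)}\}.
\]
Its $L^1$ and $L^\infty$ norms are therefore at most $C\delta_R(1+|X-x_R|)e^{-\alpha(X-x_R)}$. By \eqref{assume}, $X-x_R\ge\frac12|w_m|(t_0+t)-1$. So these norms are at most $C\delta_Re^{-c_0(t_0+t)}\le C\omega$.

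Next, $\sup_{x_1}\av{|U|^2}\le2\norm U\norm{\pd_1U}\le C\chi\cD^{1/2}$, and also $\norm{\nabla U}_{H^1}^2\le C\chi\cD^{1/2}$. The integral in \eqref{EU} is thus at most
\[
C\omega^2+C\omega\chi^{1/2}\cD^{1/4}\le C(\omega^{4/3}+\chi^2\cD).\qedhere
\]
\end{proof}

\subsection{Reformulation of the problem}
For functions of $(t,x_1)$ we write $h_x=\pd_1h$. For a pair $(V,W)$ of such functions, define the residuals
\[
\cN_1(V,W)=V_t+WV_x-VW_x,\qquad \cN_2(V,W)=W_t+WW_x-V\kappa(V)V_x-\nu VW_{xx}.
\]
Then $\cN(v^S,u_1^S)=(-\dot Xq,s\dot Xq)$ and $\cN(v^R,u_1^R)=(0,-\nu v^R\pd_1^2u_1^R)$. Every cross term in $\cN(\bar v,\bar u_1)$ contains a factor $v^S-v_m$ or a derivative of $v^S$, together with a factor $v^R-v_m$ or a derivative of $v^R$. Therefore
\begin{equation}\label{residual}
\big|\pd_1^j\big(\cN(\bar v,\bar u_1)-(-\dot Xq,s\dot Xq)\big)\big|\le C\cE\qquad(j=0,1,2).
\end{equation}
The perturbation solves
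\begin{equation}\label{pert}
D_t\phi-v\dv\psi=g_1,\qquad D_t\psi-v\kappa(v)\nabla\phi-v\LL\psi=g_2e_1,
\end{equation}
where
\begin{align*}
g_1&=\phi\,\pd_1\bar u_1-\psi_1b-\cN_1(\bar v,\bar u_1),\\
g_2&=-\psi_1\pd_1\bar u_1+(v\kappa(v)-\bar v\kappa(\bar v))b+\nu\phi\,\pd_1^2\bar u_1-\cN_2(\bar v,\bar u_1).
\end{align*}
We shall often use that $|\pd_1^j(\bar v,\bar u_1)|\le Cb$ for $1\le j\le4$, and that $\norm b_{L^1}+\norm b_{L^\infty}\le C$.

\begin{lemma}\label{shift}
Estimate \eqref{ap2} holds. Moreover,
\begin{equation}\label{transport}
\rho D_tv^S=-sq+O\big((\chi+\eta)q+\cE\big),\qquad \rho D_tv^R=c(v^R)r+O(\chi r+\cE).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{residual} and \eqref{pert},
\[
\pd_t\phi=\dot Xq+\dv(\bar v\psi-\phi u)+2\phi\dv\psi+2\phi\,\pd_1\bar u_1-2\psi_1b+O(\cE).
\]
Differentiating \eqref{orth} gives $\int q^2\pd_t\phi=2\dot X\int\phi q\,\pd_1q$. Insert the formula for $\pd_t\phi$, integrate the divergence by parts, and use \eqref{IX}. This gives
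\[
|\dot X|\le C\int_\Omega q\big(|\phi|+|\psi_1|+|\phi||\dv\psi|\big)dx+C\omega\le CG_0^{1/2}+C\omega .
\]
Since $G_0\le C\norm U_{L^\infty}^2$, \eqref{ap2} follows. In particular $|\dot X|\le C(\chi+\eta)$.

For \eqref{transport}, note that $D_tv^S=(u_1-\dot X)q$ and $D_tv^R=(u_1-u_1^R+v^Rc(v^R))r$. It remains to use
\[
q|(v,u_1)-(v^S,u_1^S)|\le C(\chi q+\cE),\qquad r|(v,u_1)-(v^R,u_1^R)|\le C(\chi r+\cE).\qedhere
\]
\end{proof}

\subsection{Estimates on the transverse averages}
This is the main step. It uses no assumption on the strength of either wave. Put
\[
Y=(\Phi,\Psi)=(\av\phi,\av{\psi_1}),\qquad V=\av v=\bar v+\Phi,\qquad W=\av{u_1}=\bar u_1+\Psi .
\]

\begin{lemma}\label{zero}
For $t\le T$, \ $\displaystyle\int_0^t\!\!\int_\R b|Y|^2dx_1d\tau\le C\cB(t)$.
\end{lemma}

\begin{proof}
In this proof spatial integrals are over $\R$. We write $d_t=\pd_t+W\pd_1$ and $c=c(v^R)$. Let $M=|Y|+|Y_x|$. The one-dimensional Sobolev inequality gives $M\le C\chi$.

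\medskip\noindent$\bullet$ \textbf{Error terms.}
Let $n_i=\cN_i(V,W)$. Averaging \eqref{NSv} and using $v\kappa(v)=\gamma p(v)$, we get
\begin{align*}
n_1={}&\av{\phi^{\ne}\dv\psi^{\ne}-\psi^{\ne}\cdot\nabla\phi^{\ne}},\\
n_2={}&\av{\phi^{\ne}(\LL\psi^{\ne})_1-\psi^{\ne}\cdot\nabla\psi_1^{\ne}}+\gamma\av{(p(v)-p(V))\pd_1\phi^{\ne}}\\
&+\gamma\av{p(v)-p(V)-p'(V)\phi^{\ne}}V_x .
\end{align*}
These terms are quadratic in $U^{\ne}$. By the Poincar\'e inequality, $N:=|n_1|+|\pd_1n_1|+|n_2|$ satisfies $\int N\le C\norm{U^{\ne}}_{H^2}^2\le C\cD$. We claim that
\begin{equation}\label{negl}
\int\Big[(\chi+\eta)\big(bM^2+|Y_x|^2+N\big)+rM|Y_x|+|Y|^3|Y_x|+\cE(M+\cE)\Big]\le C\cR .
\end{equation}
For the first group, use Jensen's inequality and the bound on $\int N$. For the second term, $r\le C\eta$ gives $\int rM|Y_x|\le C\eta^{1/2}\cD$. For the third,
\[
\int|Y|^3|Y_x|\le\norm Y_{L^\infty}^2\norm Y\norm{Y_x}\le2\norm Y^2\norm{Y_x}^2\le C\chi^2\cD .
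\]
The last term is covered by \eqref{EU}. Every term written as $O(\cR)$ below is bounded by means of \eqref{negl}.

\medskip\noindent$\bullet$ \textbf{The flux variables.}
Define
\[
F_1(V,W)=W+sV,\qquad F_2(V,W)=s(W-\nu V_x)-p(V)+p(v_m)+s^2v_m .
\]
By the definition of $n_1$ and $n_2$,
\[
d_tV=VW_x+n_1,\qquad d_tW=V\kappa(V)V_x+\nu VW_{xx}+n_2,\qquad d_t(V_x)=VW_{xx}+n_{1,x}.
\]
Hence
\begin{equation}\label{Feq}
\begin{aligned}
d_tF_1&=V(F_{2,x}+\nu F_{1,xx})+n_2+sn_1,\\
d_tF_2&=V\kappa(V)F_{1,x}+sn_2-s\nu n_{1,x}+\kappa(V)n_1 .
\end{aligned}
\end{equation}
These identities hold for any pair with its own residuals, in particular for $(v^R,u_1^R)$. Let $F^R=F(v^R,u_1^R)$ and $f=F(V,W)-F^R$. The profile equation \eqref{profile} gives
\[
f_1=\Psi+s\Phi,\qquad f_2=s\Psi-s\nu\Phi_x-p(V)+p(v^S)+p(v^R)-p(v_m).
\]
Since $|p(\bar v)-p(v^S)-p(v^R)+p(v_m)|\le C(v^S-v_m)(v_m-v^R)$, it follows that
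\begin{equation}\label{f2}
f_2=s\Psi+\kappa(\bar v)\Phi-s\nu\Phi_x+O(\Phi^2+\cE),\qquad |f|\le C(M+\cE).
\end{equation}
Subtract \eqref{Feq} for $(v^R,u_1^R)$ from \eqref{Feq} for $(V,W)$:
\begin{align*}
d_tf_1&=V(f_{2,x}+\nu f_{1,xx})+(V-v^R)F^R_{2,x}-(W-u_1^R)F^R_{1,x}+O(\cE+N),\\
d_tf_2&=V\kappa(V)f_{1,x}+\big(V\kappa(V)-v^R\kappa(v^R)\big)F^R_{1,x}-(W-u_1^R)F^R_{2,x}+O(\cE+N).
\end{align*}
By Lemma \ref{rare}, $F^R_{1,x}=(c+s)r$ and $F^R_{2,x}=c(c+s)r+O(\cE)$. Put
\[
\Sigma=\Psi-c\Phi,\qquad S_1=-(c+s)\Sigma,\qquad S_2=(c+s)\big(v^R\kappa'(v^R)\Phi-c\Sigma\big).
\]
As $r(v^S-v_m)\le\cE$, we arrive at
\begin{equation}\label{feq}
\begin{aligned}
d_tf_1&=V(f_{2,x}+\nu f_{1,xx})+rS_1+O(\cE+N),\\
d_tf_2&=V\kappa(V)f_{1,x}+rS_2+O(\cE+N+r\Phi^2).
\end{aligned}
\end{equation}

\medskip\noindent$\bullet$ \textbf{The weighted energy.}
Let $a=a_{\beta,K}$, with $\beta$ and $K$ to be chosen, and put
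\[
\cF=\frac12\Big(f_1^2+\frac{f_2^2}{\kappa(V)}\Big),\qquad \theta=\frac12\Big(\frac1\kappa\Big)'=-\frac{\kappa'}{2\kappa^2}>0 .
\]
We have $f\in C^1([0,T];L^2)\cap C([0,T];H^1)$ and $f_1\in C([0,T];H^2)$, which justifies the following computation. By \eqref{feq},
\begin{align*}
\frac{d_t\cF}V={}&(f_1f_2+\nu f_1f_{1,x})_x-\nu f_{1,x}^2+\theta(V)W_xf_2^2\\
&+\frac rV\Big(f_1S_1+\frac{f_2S_2}{\kappa(V)}\Big)+O\big(|f|(\cE+N+r\Phi^2)\big).
\end{align*}
Here $W_x=-sq+cr+\Psi_x$. The proof of \eqref{transport} also applies with $(V,W)$ in place of $(v,u_1)$, so
\[
a_x=a(\beta q-Kr),\qquad \frac{d_ta}V=-a(\beta sq+Kcr)+O\big((\chi+\eta)b+\cE\big).
\]
Finally, $(1/V)_t+(W/V)_x=-n_1/V^2$, and therefore
\begin{equation}\label{reynolds}
\frac d{dt}\int\frac hV=\int\frac{d_th}V-\int\frac{hn_1}{V^2}.
\end{equation}
Apply \eqref{reynolds} to $h=a\cF$. In the terms carrying the factor $r$, we replace $V$ by $v^R$ and $f_2$ by $\hat f_2:=s\Psi+c^2\Phi$, and we discard $K\nu arf_1f_{1,x}$. By \eqref{f2} and \eqref{negl}, this costs $O(\cR)$. The result is
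\begin{equation}\label{energy}
\frac d{dt}\int\frac{a\cF}V+\int a(P^S+rP^R)=\int a\theta(V)\Psi_xf_2^2+O(\cR),
\end{equation}
where
\begin{align*}
P^S&=\nu f_{1,x}^2+s\theta(V)qf_2^2+\beta q\big(s\cF+f_1f_2+\nu f_1f_{1,x}\big),\\
P^R&=\frac K{2c}(cf_1-\hat f_2)^2-c\,\theta(v^R)\hat f_2^2-\frac1{v^R}\Big(f_1S_1+\frac{\hat f_2S_2}{c^2}\Big).
\end{align*}

\medskip\noindent$\bullet$ \textbf{Positivity of $P^S$ and $P^R$.}
We have $s\cF\ge\frac s2f_1^2$ and $|f_1f_2|+\nu|f_1f_{1,x}|\le\frac s4f_1^2+\frac2s(f_2^2+\nu^2f_{1,x}^2)$. Hence
\[
P^S\ge\frac{\beta s}4qf_1^2+\Big(s\theta(V)-\frac{2\beta}s\Big)qf_2^2+\Big(\nu-\frac{2\beta\nu^2q}s\Big)f_{1,x}^2 .
\]
We fix $\beta$ so small that $P^S\ge c_0q|f|^2$.

In terms of $\Sigma$ and $\Phi$,
\[
f_1=\Sigma+(c+s)\Phi,\qquad \hat f_2=s\Sigma+c(c+s)\Phi,\qquad cf_1-\hat f_2=(c-s)\Sigma .
\]
The coefficient of $\Phi^2$ in $P^R$ is therefore
\[
(c+s)^2\Big(-c^3\theta(v^R)-\frac{\kappa'(v^R)}c\Big)=\frac{(c+s)^2|\kappa'(v^R)|}{2c}.
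\]
Thus, with $C$ independent of $K$,
\[
P^R\ge\frac{K(c-s)^2}{2c}\Sigma^2+\frac{(c+s)^2|\kappa'(v^R)|}{2c}\Phi^2-C(\Sigma^2+|\Sigma\Phi|).
\]
Since $\underline v\le v^R\le v_m$, we have $c\ge c(v_m)>s$. We can therefore fix $K$ so large that $P^R\ge c_0|Y|^2$. Neither $\beta$ nor $K$ depends on $\chi$ or $\eta$.

\medskip\noindent$\bullet$ \textbf{The cubic term.}
The integral on the right of \eqref{energy} is not controlled by $\cR$. We show that it is a time derivative up to $O(\cR)$. Write $\bar\theta=\theta(\bar v)$ and $\bar\kappa=\kappa(\bar v)$. Every smooth function $B$ of $(v^S,v^R)$ satisfies $|B_x|+|d_tB|\le Cb$. So \eqref{f2}, \eqref{negl} and an integration by parts give
\begin{align*}
\int a\theta(V)\Psi_xf_2^2&=\int a\bar\theta\,\Psi_x(s\Psi+\bar\kappa\Phi)^2+O(\cR)\\
&=\int a\bar\theta\big(\bar\kappa^2\Phi^2\Psi_x-s\bar\kappa\Psi^2\Phi_x\big)+O(\cR).
\end{align*}
Subtracting $\cN(\bar v,\bar u_1)$ from $\cN(V,W)$ and using \eqref{residual}, we get
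\[
\Big|\frac{d_t\Phi}V-\Psi_x\Big|+\Big|\frac{d_t\Psi}V-\kappa(V)\Phi_x-\nu\Psi_{xx}\Big|\le C\big((\chi+\eta)b+\cE+N\big).
\]
Also $|\int a\bar\theta\Psi^2\Psi_{xx}|\le C\int(|\Psi|\Psi_x^2+b\Psi^2|\Psi_x|)\le C\cR$. By \eqref{reynolds},
\[
\frac d{dt}\int\frac{a\bar\theta}{3V}(\bar\kappa^2\Phi^3-s\Psi^3)=\int a\bar\theta\big(\bar\kappa^2\Phi^2\Psi_x-s\bar\kappa\Psi^2\Phi_x\big)+O(\cR).
\]
Consequently the corrected energy
\[
\cA=\int\frac aV\Big(\cF-\frac{\bar\theta}3(\bar\kappa^2\Phi^3-s\Psi^3)\Big)
\]
satisfies $\frac d{dt}\cA+c_0\int(q|f|^2+r|Y|^2)\le C\cR$. Moreover $\cA(0)\le C(\norm{U(0)}_{H^1}^2+\eta^2)$ and $\cA(t)\ge-C\chi\norm{U(t)}^2$. Hence
\begin{equation}\label{fluxbound}
\int_0^t\!\!\int\big(q|f|^2+r|Y|^2\big)\le C\cB(t).
\end{equation}

\medskip\noindent$\bullet$ \textbf{Recovering $Y$ in the shock layer.}
By \eqref{f2},
\[
s\nu\Phi_x-(\kappa(v^S)-s^2)\Phi=sf_1-f_2+O\big(\Phi^2+\cE+(v_m-v^R)|\Phi|\big).
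\]
Condition \eqref{orth} says that $\int\Phi q^2=0$. Apply Lemma \ref{hardy}, translated by $X(t)$, and use $q(v_m-v^R)\le\cE$. This gives $\int q\Phi^2\le C\int q|f|^2+C\cR$. The same bound holds for $\Psi=f_1-s\Phi$. Together with \eqref{fluxbound}, this proves the lemma.
\end{proof}

\subsection{Estimates on the non-zero modes}
Transversal stability is used only in the next lemma.

\begin{lemma}\label{nonzero}
For $t\le T$, \ $\displaystyle\int_0^t\!\!\int_\Omega b|U^{\ne}|^2dx\,d\tau\le C\cB(t)$.
\end{lemma}

\begin{proof}
There is nothing to prove if the solution is independent of $x'$. Otherwise the shock is transversally stable. For $j\in\{2,3\}$ let $Z=(\varphi,\zeta)=\pd_jU=\pd_j(v,u)$. Then $\av Z=0$. Differentiating \eqref{NSv} gives $\pd_tZ=\cL[v,u]Z$, where
\[
\cL[v,u]Z=\begin{pmatrix}
-u\cdot\nabla\varphi-\zeta\cdot\nabla v+\varphi\dv u+v\dv\zeta\\[2pt]
-u\cdot\nabla\zeta-\zeta\cdot\nabla u+\nabla(v\kappa(v)\varphi)+v\LL\zeta+\varphi\LL u
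\end{pmatrix}.
\]
The operator $\cL^S=\cL[v^S,u_1^Se_1]$ is \eqref{L} translated by $X(t)$, and
\begin{equation}\label{difference}
\begin{aligned}
|(\cL[v,u]-\cL^S)Z|\le{}&C(|U|+v_m-v^R+r)\big(|Z|+|\nabla Z|+|\nabla^2\zeta|\big)\\
&+C\big(|\nabla U|+|\nabla^2\psi|\big)|Z| .
\end{aligned}
\end{equation}

The factor $v_m-v^R$ need not be small, so we cut off the rarefaction. Choose a smooth $\Pi_0:[0,\infty)\to[0,1]$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. Put $\Pi=\Pi_0((v_m-v^R)/\eta^{1/2})$, or $\Pi=1$ if $\eta=0$. By Lemma \ref{rare},
\[
\Pi\,(v_m-v^R)+|\pd_t\Pi|+|\pd_1\Pi|+|\pd_1^2\Pi|\le C\eta^{1/2}.
\]
Where $\Pi\ne1$ we have $q\le\cE/\eta^{1/2}\le C\eta^{1/2}$. Hence
\begin{equation}\label{bcut}
b\le C\Pi^2+C\eta^{1/2}.
\end{equation}

The function $\tilde Z(t,x)=(\Pi Z)(t,x+X(t)e_1)$ lies in $H^1(0,T;\cH)\cap L^2(0,T;\Dom\cL)$. The expression $\pd_t\tilde Z-\cL\tilde Z$ is the corresponding translate of
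\[
g=\Pi(\cL[v,u]-\cL^S)Z+(\pd_t\Pi)Z-[\cL^S,\Pi]Z+\dot X\pd_1(\Pi Z).
\]
We have $\norm Z_{L^3}\le C\chi$ and
\[
\norm Z_{H^1}+\norm{\nabla^2\zeta}+\norm{\nabla U}_{L^6}+\norm{\nabla^2\psi}_{L^6}\le C\cD^{1/2}.
\]
With \eqref{difference} and \eqref{ap2}, this gives $\norm g\le C(\chi+\eta^{1/2})\cD^{1/2}$. Duhamel's formula, Lemma \ref{semigroup} and Young's convolution inequality yield
\[
\int_0^t\norm{\Pi\pd_jU}^2d\tau\le C\norm{\pd_jU(0)}^2+C\int_0^t\norm g^2d\tau\le C\cB(t).
\]
Finally, the Poincar\'e inequality and \eqref{bcut} give
\[
\int_\Omega b|U^{\ne}|^2dx\le C\norm{\Pi\nabla_{x'}U}^2+C\eta^{1/2}\cD .\qedhere
\]
\end{proof}

Lemmas \ref{zero} and \ref{nonzero}, together with \eqref{ap2}, imply
\begin{equation}\label{key}
\int_0^t(G_0+|\dot X|^2)\,d\tau\le C\cB(t).
\end{equation}
In the remaining estimates, terms of size $G_0$ may therefore appear with large coefficients.

\subsection{Estimates on $\norm U$}
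For $k=0,1,2$ set
\[
\cD_k=G+\sum_{j=1}^k\norm{\nabla^j\phi}^2+\sum_{j=1}^{k+1}\norm{\nabla^j\psi}^2,
\]
so that $\cD_2=\cD$. From now on $a=a_{K,K}$, with a new choice of $K$ in each of the next two lemmas. Since $c(v^R)>s$, \eqref{transport} gives, for small $\chi_0$,
\begin{equation}\label{Da}
\rho D_ta\le Ka\Big(-\frac s2b+C\cE\Big),\qquad |D_ta|+|\nabla a|\le CKab,
\end{equation}
with $C$ independent of $K$. We also use the identity $\frac d{dt}\int\rho h=\int\rho D_th$.

\begin{lemma}\label{L2}
For $t\le T$, \ $\displaystyle\norm{U(t)}^2+\int_0^t\cD_0\,d\tau\le C\cB(t)$.
\end{lemma}

\begin{proof}
The relative entropy $\cQ=\int_{\bar v}^v(p(\bar v)-p(y))\,dy+\frac12|\psi|^2$ is comparable to $|U|^2$. With $\varpi=p(v)-p(\bar v)$, we have
\begin{gather*}
D_t\cQ=-\varpi D_t\phi-(\varpi-p'(\bar v)\phi)D_t\bar v+\psi\cdot D_t\psi,\\
\kappa(v)\nabla\phi=-\nabla\varpi-(\kappa(v)-\kappa(\bar v))be_1 .
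\end{gather*}
Since $|D_t\bar v|\le Cb$, \eqref{pert} gives
\[
\rho D_t\cQ=-\dv(\varpi\psi)+\psi\cdot\LL\psi+O\big(b(\phi^2+\psi_1^2)+q|\dot X|^2+\cE|U|\big).
\]
Multiply by $a$ and integrate. The pressure term becomes $\int\pd_1a\,\varpi\psi_1=O(G_0)$. The viscous term satisfies
\[
\int a\psi\cdot\LL\psi\le-\frac\mu2\int a|\nabla\psi|^2+CK^2\int ab|\psi|^2,
\]
with $C$ independent of $K$. By \eqref{Da} and \eqref{EU}, the weight contributes at most $-\frac{Ks}2\int ab\cQ+O(\cR)$. Fix $K$ so small that this absorbs the term of order $K^2$. Then
\[
\frac d{dt}\int a\rho\cQ+c_0\cD_0\le C(G_0+|\dot X|^2+\cR).
\]
Integrate in time and use \eqref{key}.
\end{proof}

\subsection{Estimates on $\norm{\nabla U}$ and $\norm{\nabla^2U}$}
A strong shock amplifies density gradients. We compensate by taking $K$ large, as in the damping estimates of Mascia-Zumbrun \cite{MZ}.

\begin{lemma}\label{high}
For $k=0,1$ and $t\le T$,
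\[
\norm{U(t)}_{H^{k+1}}^2+\int_0^t\cD_{k+1}\,d\tau\le C\Big(\norm{U(t)}_{H^k}^2+\int_0^t\cD_k\,d\tau+\cB(t)\Big).
\]
\end{lemma}

\begin{proof}
For a multi-index with $|\alpha|=k$, put $(\phi_\alpha,\psi_\alpha)=\pd^\alpha U$. Differentiating \eqref{pert} gives
\begin{equation}\label{diff}
D_t\nabla\phi_\alpha-v\nabla\dv\psi_\alpha=A_\alpha,\qquad D_t\psi_\alpha-v\kappa(v)\nabla\phi_\alpha-v\LL\psi_\alpha=B_\alpha .
\end{equation}
By the Leibniz rule and \eqref{residual},
\begin{equation}\label{AB}
|A_\alpha|+|B_\alpha|\le Cb\big(|\nabla^{k+1}\phi|+L_k\big)+C\cE+CN_k,
\end{equation}
where
\begin{gather*}
L_k=\sum_{j=0}^k|\nabla^jU|+|\nabla^{k+1}\psi|+|\dot X|,\\
N_0=|\nabla U|^2,\qquad N_1=|\nabla U|^2+|\nabla\psi||\nabla^2\phi|+|\nabla\phi||\nabla^2\psi| .
\end{gather*}
By \eqref{ap2}, $\int bL_k^2\le C(\cD_k+\cR)$. The Sobolev inequalities give
\[
\norm{N_k}\le\norm{\nabla U}_{L^4}^2+\norm{\nabla\psi}_{L^\infty}\norm{\nabla^2\phi}+\norm{\nabla\phi}_{L^3}\norm{\nabla^2\psi}_{L^6}\le C\chi\cD^{1/2}.
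\]
Hence $\int N_k(|\nabla\phi_\alpha|+|\psi_\alpha|)\le C\chi\cD$. For $k=0$, the term with $\psi$ is bounded by using $\norm\psi_{L^\infty}\le C\chi$ instead.

Consider the classical functional $J_\alpha=\frac\nu2|\nabla\phi_\alpha|^2-\psi_\alpha\cdot\nabla\phi_\alpha$. It satisfies
\begin{equation}\label{Jlower}
J_\alpha+\nu^{-1}|\psi_\alpha|^2\ge\frac\nu4|\nabla\phi_\alpha|^2,
\end{equation}
and \eqref{diff} gives
\begin{equation}\label{Jeq}
\begin{aligned}
\rho D_tJ_\alpha+\kappa(v)|\nabla\phi_\alpha|^2={}&\mu\nabla\phi_\alpha\cdot\curl\curl\psi_\alpha-\psi_\alpha\cdot\nabla\dv\psi_\alpha\\
&+\rho(\nu\nabla\phi_\alpha-\psi_\alpha)\cdot A_\alpha-\rho\nabla\phi_\alpha\cdot B_\alpha .
\end{aligned}
\end{equation}
We multiply \eqref{Jeq} by $a$ and integrate. For $k=1$ this is justified by Friedrichs' commutator lemma, because $\nabla u\in L^2(0,T;L^\infty)$ and $D_t\nabla\phi_\alpha\in L^2(0,T;L^2)$. Let $C_K$ denote constants that may depend on $K$.

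After integration by parts, the first two terms on the right of \eqref{Jeq} contribute
\[
\mu\int(\nabla a\times\nabla\phi_\alpha)\cdot\curl\psi_\alpha+\int\dv(a\psi_\alpha)\dv\psi_\alpha\le\frac12\int a\kappa(v)|\nabla\phi_\alpha|^2+C_K\cD_k .
\]
By \eqref{AB} and \eqref{EU}, the last two terms contribute at most
\[
C_*\int ab|\nabla^{k+1}\phi|^2+C_K(\cD_k+\cR),
\]
where $C_*$ does not depend on $K$. By \eqref{Da}, \eqref{Jlower} and Lemma \ref{interaction},
\[
\int\rho(D_ta)J_\alpha\le-\frac{Ks\nu}8\int ab|\nabla\phi_\alpha|^2+C_K(\cD_k+\cR).
\]
Sum over $|\alpha|=k$, and fix $K$ so large that the negative term absorbs the terms containing $C_*$. We obtain
\begin{equation}\label{density}
\frac d{dt}\sum_{|\alpha|=k}\int a\rho J_\alpha+c_0\norm{\nabla^{k+1}\phi}^2\le C(\cD_k+\cR).
\end{equation}

Next, multiply the second equation in \eqref{diff} by $-\LL\psi_\alpha$ and integrate. Since $\norm{\LL\psi_\alpha}\ge\mu\norm{\nabla^2\psi_\alpha}$, we get
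\begin{equation}\label{velocity}
\begin{aligned}
&\frac d{dt}\big(\mu\norm{\nabla\psi_\alpha}^2+(\mu+\lambda)\norm{\dv\psi_\alpha}^2\big)+c_0\norm{\nabla^2\psi_\alpha}^2\\
&\qquad\le C\big(\norm{\nabla\psi_\alpha}^2+\norm{\nabla\phi_\alpha}^2+\norm{B_\alpha}^2\big)\le C\big(\norm{\nabla^{k+1}\phi}^2+\cD_k+\cR\big).
\end{aligned}
\end{equation}
Add a small multiple of \eqref{velocity}, summed over $\alpha$, to \eqref{density}. Integrating in time and using \eqref{Jlower} proves the lemma.
\end{proof}

\subsection{Proof of Proposition \ref{apriori}}
Apply Lemma \ref{L2}, then Lemma \ref{high} with $k=0$ and $k=1$, and add \eqref{key}. This gives
\begin{align*}
&\norm{U(t)}_{H^2}^2+\int_0^t(\cD+|\dot X|^2)\,d\tau\\
&\qquad\le C\Big(\norm{U(0)}_{H^2}^2+\eta^{1/3}+\chi\norm{U(t)}^2+(\chi+\eta^{1/2})\int_0^t\cD\,d\tau\Big).
\end{align*}
All the weights were fixed independently of $\chi$, $\eta$, $T$, $t_0$ and $v_-$, so $C$ does not depend on these quantities. For small $\chi_0$ the last two terms are absorbed by the left side, and \eqref{ap1} follows. Estimate \eqref{ap2} was proved in Lemma \ref{shift}. \qed

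\end{document}
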